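\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjec}{Conjecture}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BH}{\mathbb H}
\newcommand{\BP}{\mathbb P}
\newcommand{\f}{\mathfrak}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\RH}{\mathrm H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Gross--Prasad for Harish-Chandra modules]{The local Gross--Prasad conjecture for Harish-Chandra modules in every corank}
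\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Archimedean local Gross--Prasad conjecture, proved by C.~Chen, counts continuous Bessel functionals. In positive corank it is false in general without continuity. We replace the Bessel subgroup by a $\theta$-stable subalgebra. We prove that the homology of this subalgebra on the Harish-Chandra module is, up to a shift, the Schwartz homology of the Bessel model. This holds over $\BR$ and $\BC$, in every corank and every degree, for all pairs of Casselman--Wallach representations. In particular, the conjecture holds in a purely algebraic form.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

B.~Gross and D.~Prasad \cite{GP1,GP2} predicted which member of a generic $L$-packet of a product of two special orthogonal groups carries a Bessel functional. Over Archimedean fields their prediction is a theorem of C.~Chen \cite{Ch}, and it concerns continuous functionals on smooth representations. This article proves a form of the theorem that involves only Harish-Chandra modules. We obtain it by computing the entire homology of the Bessel model algebraically, for arbitrary representations.

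The setting is as follows. Let $F=\BR$ or $\BC$, and let $V=W\perp V_0$ be a non-degenerate quadratic space over $F$ with $V_0$ split of dimension $2r+1$. We call $(W,V)$ a \emph{relevant pair of corank $r$}. Put $G_V=\SO(V)$ and $G_W=\SO(W)$. The group $G_V\times G_W$ contains the Bessel subgroup $H=\Delta G_W\ltimes N$, which carries a unitary character $\xi$. For a Casselman--Wallach representation $\pi=\pi_V\boxtimes\pi_W$, let $m(\pi)$ be the dimension of the space of continuous $(H,\xi)$-equivariant functionals on $\pi$.

For a generic $L$-parameter $\phi$, let $\Pi^{\mathrm{rel}}_\phi$ be the union of the $L$-packets of $\phi$ over the relevant pure inner forms. With the Whittaker normalization of \cite{GP2}, its members $\pi$ are labelled by characters $\eta_\pi$ of the component group of $\phi$. Let $\eta_\phi$ be the character defined by root numbers in \cite[\S10]{GP1}.

\begin{conjec}[Gross--Prasad]\label{conj}
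For generic $\phi$ one has $\sum_{\pi\in\Pi^{\mathrm{rel}}_\phi}m(\pi)=1$, and the member with $m(\pi)=1$ satisfies $\eta_\pi=\eta_\phi$.
\end{conjec}

Chen's proof over $\BR$ rests on the tempered case \cite{Luo,CL} and on the method of M\oe glin and Waldspurger \cite{MW}.

The packet and its labels depend only on the Harish-Chandra modules $\pi^{\alg}$, whereas the definition of $m(\pi)$ uses the topology. For $r>0$ the topology cannot simply be ignored. For example, take $W=0$ and $G_V=\SO(r+1,r)$. By Kostant \cite{Ko2}, the Harish-Chandra module of a principal series has $2^rr!$ independent Whittaker functionals, and the continuous ones form a line.

We therefore change the subgroup. Fix a Cartan involution $\theta$ preserving $W$, with maximal compact subgroups $K_W\subset K_V$. The pair $(N,\xi)$ is attached to a principal nilpotent element of $\f{so}(V_0)$. Its Kostant--Sekiguchi partner gives a $\theta$-stable nilpotent subalgebra $\f u$ of the complexified Lie algebra $\f g_V$, with a character $\chi$. Both are written out in Section \ref{s:theta}. Put $d=\dim(\f u\cap\f k_V)$, and let $\sgn$ be the character of $G_W$ whose kernel is the identity component. Our main result is the following.

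\begin{thm}\label{main}
Let $(W,V)$ be a relevant pair of any corank $r$ over $\BR$ or $\BC$. Let $\pi_V,\pi_W$ be Casselman--Wallach representations of $G_V,G_W$. For every $i$ there is an isomorphism of finite-dimensional spaces
\[
\RH_i\big(H,(\pi_V\boxtimes\pi_W)\otimes\xi^{-1}\big)\simeq
\RH_{i+d}\big(\f g_W\ltimes\f u,K_W;\ \pi_V^{\alg}\otimes\pi_W^{\alg}\otimes\chi^{-1}\otimes\sgn^r\big),
\]
where the left side is Schwartz homology.
\end{thm}

No irreducibility, genericity or unitarity is assumed. For $r>0$ our isomorphism depends on auxiliary choices, and we do not claim that it is canonical.

In degree zero the theorem is a statement about bilinear forms. Define
\[
J(\pi_V)=\RH_d(\f u,\pi_V^{\alg}\otimes\chi^{-1})\otimes\sgn^r,\qquad
m^{\alg}(\pi)=\dim\Hom_{\f g_W,K_W}\big(J(\pi_V)\otimes\pi_W^{\alg},\BC\big).
\]

\begin{thm}\label{GPalg}
We have $m^{\alg}(\pi)=m(\pi)$ for all $\pi=\pi_V\boxtimes\pi_W$. Consequently Conjecture \ref{conj} holds with $m^{\alg}$ in place of $m$, in every corank, over $\BR$ and $\BC$.
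\end{thm}

The proof also gives a multiplicity formula for smooth representations. In it, cohomological induction takes the role that parabolic induction has in \cite{MW,Ch}. Let $F=\BR$, and let $V_0$ have signature $(r+1,r)$ with $r\geqslant1$. Let $\BP\subset V_0$ be a positive definite plane. Write $C_n\pi_W$ for the representation of $\SO(W\perp\BP)$ that is cohomologically induced from $\pi_W$ and the $n$-th character of $\SO(\BP)$, normalized as in Section \ref{s:real}.

\begin{thm}\label{discrete}
For all sufficiently large $n$, the Bessel homology of $\pi_V\boxtimes\pi_W$ in corank $r$ is isomorphic to that of $\pi_V\boxtimes C_n\pi_W$ in corank $r-1$. In particular $m(\pi_V\boxtimes\pi_W)=m(\pi_V\boxtimes C_n\pi_W)$.
\end{thm}

The subject of this article is the case $r>0$. The closest earlier results are those of Matumoto \cite{Ma} on continuous Whittaker functionals and nilpotent orbits, and of Yamashita \cite{Ya}, who uses a Cayley transform to study generalized Whittaker models of highest weight modules. The functor $J$ is modelled on the Whittaker reduction of Ginzburg \cite{Gi} and the restriction functor of Losev \cite{Lo}.

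The case $r=0$ starts our induction. There $\f u=0$, and in degree zero the assertion is the automatic continuity expected in \cite[Remark 10.2]{Kob}. Special cases are treated in \cite{FO} and in the recent preprint \cite{Pre}. For other subgroups see \cite{AGKL,BD,HT,XY}. We need this case for all representations and all degrees, so we include a full proof.

The induction lowers the corank on both sides. On the smooth side this is done by parabolic induction with a generic character, as in \cite{GGP,JSZ,Xue}. On the algebraic side it is done by cohomological induction. Both steps use root exchange (compare \cite{GGS}). Over $\BC$ the two inductions agree for generic characters. Over $\BR$ they give representations of different real forms. We connect them by passing to a space of dimension $\dim V+1$, where they can be applied in either order.

\textit{Organization.}
Section \ref{s:prelim} defines the two homologies and derives Theorem \ref{GPalg} from Theorem \ref{main}. Section \ref{s:basic} treats the basic case $r=0$. Section \ref{s:complex} contains the reductions common to both fields and the proof over $\BC$. Section \ref{s:real} contains the proof over $\BR$ and that of Theorem \ref{discrete}.

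\section{Gross--Prasad triples and their $\theta$-stable forms}\label{s:prelim}

For a quadratic space $(E,q)$ we regard $G_E=\SO(E)$ as a real Lie group. We write $\f{so}(E)$ for its Lie algebra and $\f g_E=\f k_E\oplus\f p_E$ for the complexified Cartan decomposition. The centre of $U(\f g)$ is $\CZ(\f g)$. The operator $a\wedge b$ is $v\mapsto q(b,v)a-q(a,v)b$, and $\BH$ is a hyperbolic plane. Harish-Chandra modules have finite length. We pass freely between them and Casselman--Wallach representations \cite{BK,Wa}.

Let $\f a$ be a complex Lie algebra and $L$ a compact group such that $(\f a,L)$ is a pair in the sense of \cite{KV}. Then $\RH_i(\f a,L;M)$ is the homology of $(\wedge^\bullet(\f a/\f l)\otimes M)^L$. If $L$ is maximal compact in an almost linear Nash group $A$ and $M$ is a smooth Fr\'echet representation of moderate growth, this is the Schwartz homology $\RH_i(A,M)$ \cite[\S7]{CS}. The complex involves only $L$-finite vectors, so the usual algebraic spectral sequences apply to it. If $\RH_0(A,M)$ is finite-dimensional, it is Hausdorff by the open mapping theorem, and its dual is the space of continuous invariant functionals.

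\subsection{Gross--Prasad triples}\label{s:triples}
After rescaling $q$, the space $V_0$ has a basis $z=(z_{-r},\dots,z_r)$ with $q(z_i,z_j)=\delta_{i,-j}$. We call such a basis \emph{standard}. Over $\BR$ the rescaling makes the signature of $V_0$ equal to $(r+1,r)$. Let $\f n(z)\subset\f{so}(V)$ be the nilradical of the stabilizer of the flag with ordered basis $z_r,\dots,z_1$, and put
\[
\lambda(X)=\sum_{i=0}^{r-1}q(z_{-i-1},Xz_i),\qquad X\in\f{so}(V).
\]
Then $N=\exp\f n(z)$, and $\xi(g\exp X)=\psi(\lambda(X))$ for $g\in\Delta G_W$, where $\psi$ is a non-trivial unitary character of $F$. We write $B_i(\pi_V,\pi_W)$ for the left side of Theorem \ref{main}. The representation of the larger group is always written first.

By Witt's theorem and conjugation by the diagonal torus, $(H,\xi)$ is unique up to $\mathrm O(V)\times\mathrm O(W)$. Moreover $B_i$ does not change when either representation is conjugated by the full orthogonal group. Indeed, $\Delta\mathrm O(W)$ preserves $(H,\xi)$, and one of $V,W$ has odd dimension. So in $B_i$ the quadratic spaces need only be specified up to isometry.

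\subsection{$\theta$-stable triples}\label{s:theta}
Let $F=\BR$. Choose an involution $\theta\in\mathrm O(V)$ preserving $W$ such that $q(\cdot,\theta\,\cdot)$ is positive definite. Choose a standard basis $z$ of $V_0\otimes\BC$ with
\[
\theta z_i=(-1)^{r-i}z_i,\qquad \overline{z_i}\in\BC z_{-i}.
\]
Put $\f u=\f n(z)\subset\f g_V$ and $\chi=\lambda|_{\f u}$.

Let $F=\BC$. Choose a standard basis $z$ of $V_0$. Choose an antilinear involution $\theta$ of $V$ such that $q(\cdot,\theta\,\cdot)$ is a positive definite Hermitian form and $\theta z_i=z_{-i}$. The map $X\mapsto(X,\theta X\theta)$ identifies $\f g_V$ with $\f{so}(V)\oplus\f{so}(V)$, and $\f k_V$ with the diagonal. Put $\f u=\f n(z)\oplus\f n(z)$ and $\chi=(\lambda,-\lambda)$.

In both cases $(\f g_W,K_W)$ normalizes $\f u$ and fixes $\chi$, and $\chi$ vanishes on $\f u\cap\f k_V$. The symbol $\chi^{-1}$ denotes the line on which $\f u$ acts by $-\chi$. Over $\BR$, the restriction of $\sgn$ to $K_W$ is the determinant on the positive part $W^+$. We write $b_i(\pi_V,\pi_W)$ for the right side of Theorem \ref{main}.

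\subsection{Some functors and vanishing theorems}
We use the following facts. Here $\ind$ is unnormalized Schwartz induction, and $\delta$ stands for a quotient of modulus characters.

\begin{itemize}
\item[(H1)] \cite[\S7]{CS} For a Nash subgroup $S\subset A$ and a nuclear representation $\pi$ of $A$, we have $\RH_i(A,\pi\widehat\otimes\ind_S^A\sigma)\simeq\RH_i(S,\pi\widehat\otimes\sigma\otimes\delta)$.

\item[(H2)] \cite[\S8]{CS} Let $Y\subset X$ be a closed Nash submanifold with conormal bundle $\mathcal N$, and let $\mathcal E$ be a tempered bundle on $X$. The Schwartz sections on $X$, modulo those on $X-Y$, have a complete decreasing filtration. Its graded pieces are the Schwartz sections of $\Sym^k\mathcal N\otimes\mathcal E|_Y$, $k\geqslant0$. By the Mittag-Leffler argument, a completely filtered representation has zero homology if all its graded pieces do.

\item[(H3)] \cite[Ch.~VII]{KV} Let $\f l\oplus\f w$ be a parabolic subalgebra of $\f g$ and $M$ a $\f g$-module. Then $\CZ(\f g)$ acts on the $\f w$-homology and cohomology of $M$ through the Harish-Chandra homomorphism to $\CZ(\f l)$ (Casselman--Osborne). In particular, suppose that a cofinite ideal of $\CZ(\f g)$ kills $M$, and let $h$ be central in $\f l$. Then $\RH_*(\f w,M)$ is killed by a non-zero polynomial in $h$ that depends only on the ideal.

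\item[(H4)] \cite[Ch.~VII]{KV} Let $Z$ be a Harish-Chandra module. Call a module $M$ \emph{$Z$-negligible} if each of its vectors is killed by an element of $\CZ(\f g)$ that acts invertibly on the contragredient of $Z$. Then $\RH_*(\f g,K;M\otimes Z)=0$ (Wigner's lemma).

\item[(H5)] \cite[Chs.~I, II, XI]{KV} Let $\CH$ be the algebra of $K$-finite distributions on $G$ supported on $K$. For a subpair $(\f q,L)$ of $(\f g,K)$ and a $(\f q,L)$-module $Z$, the derived induced modules are $\CL_j(Z)=\RH_j(\f q,L;\CH\otimes Z)$. If they vanish for $j\neq a$, then
\[
\RH_i(\f g,K;\Pi\otimes\CL_a(Z))\simeq\RH_{i+a}(\f q,L;\Pi\otimes Z),
\]
naturally in the bounded complex $\Pi$ of $(\f g,K)$-modules. The vanishing holds with $a=0$ when $\f q\cap\f k=\f l$. For a real parabolic subgroup $Q$ and a Casselman--Wallach representation $\sigma$ of its Levi factor, $(\ind_Q^G\sigma)^{\alg}=\CL_0(\sigma^{\alg}\otimes\delta)$.

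\item[(H6)] Let $\kappa,\varpi$ be operators on a vector space, with $[\varpi,\kappa]=\pm1$ and $\kappa$ locally nilpotent. Then the space is $\BC[\varpi]\otimes\ker\kappa$ (Kashiwara's lemma). So $\kappa$ is surjective, $\varpi$ is injective, and $\ker\kappa\to\coker\varpi$ is bijective.
\end{itemize}

\subsection{The algebraic multiplicity}

\begin{lem}\label{below}
For every $(\f g_V,K_V)$-module $M$ and every $j<d$, we have $\RH_j(\f u,M\otimes\chi^{-1})=0$.
\end{lem}
\begin{proof}
The pair $(\f u,\chi)$ comes from an even $\f{sl}_2$-triple, whose neutral element multiplies $z_i$ by $2i$ and kills $W$. Namely, $\f u$ is the sum of the eigenspaces with eigenvalue at least $2$, and $\chi$ is the pairing with the nilnegative element. Put $\mathcal Q=\BC_\chi\otimes_{U(\f u)}U(\f g_V)$. By \cite[\S5]{GG}, the adjoint action of $\f u$ on $\mathcal Q$ has no higher cohomology. So $\mathcal Q$ is an injective rational module for the unipotent group $\exp\f u$, that is, a sum of copies of its coordinate ring. The same then holds for $\exp\f u_0$, where $\f u_0=\f u\cap\f k_V$.

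Hence $\RH_j(\f u_0,\mathcal Q\otimes X)=0$ for $j\ne d$ and every locally nilpotent $\f u_0$-module $X$. Now apply the Hochschild--Serre spectral sequence of the subalgebra $\f u_0$ to $\RH_*(\f g_V,\mathcal Q\otimes M)=\RH_*(\f u,M\otimes\chi^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GPalg} from Theorem \ref{main}]
Lemma \ref{below} gives
\[
b_0(\pi_V,\pi_W)=\RH_0(\f g_W,K_W;J(\pi_V)\otimes\pi_W^{\alg}).
\]
So $\dim b_0=m^{\alg}(\pi)$. Since $B_0$ is finite-dimensional, $\dim B_0=m(\pi)$. The last assertion now follows from Chen's theorem \cite{Ch}.
\end{proof}

\section{The basic case}\label{s:basic}

In this section $V=W\perp Fe$ with $q(e,e)=1$, $G=G_V\times G_W$, $K=K_V\times K_W$ and $H=\Delta G_W$.

\begin{pro}\label{basic}
For every Casselman--Wallach representation $\pi$ of $G$ and every $i$, the natural map $\RH_i(\f h,K_W;\pi^{\alg})\to\RH_i(H,\pi)$ is an isomorphism of finite-dimensional spaces.
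\end{pro}

\subsection{A lemma on nilpotent matrices}

\begin{lem}\label{matrix}
Let $v_1,\dots,v_n$ be an orthonormal basis of a Hilbert space, and let $\mathbf V_i$ be the span of $v_1,\dots,v_i$. Let $e=\sum y_iv_i$ with $y_n\neq0$, and put $S=\{i:y_i\ne0\}$. Let $\eta$ be a nilpotent operator such that $\eta$ and $\eta^*$ map each $\mathbf V_i$ into $\mathbf V_{i-1}+\BC e$. Then the block $\eta_{SS}$ of the matrix of $\eta$ is zero.
\end{lem}
\begin{proof}
We may assume $y_i\geqslant0$. By hypothesis there are scalars $u_i,u_i'$ with $\eta_{ji}=u_iy_j$ and $\eta_{ij}=u_i'y_j$ for $j\geqslant i$. For $k\in S$ put $e_k=\sum_{j\geqslant k}y_jv_j$. These real vectors are linearly independent. The formulas for the entries show three things.
\begin{itemize}
\item The block $\eta_{S^cS^c}$ is zero.
\item For $i,j\in S$, the ratio $\eta_{ij}/y_iy_j$ depends only on $\min(i,j)$. Hence $\eta_{SS}=\sum_{k\in S}m_ke_ke_k^{t}$ for some scalars $m_k$.
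\item For $i\notin S$, the $i$-th column and the transposed $i$-th row are multiples of $e_k$, where $k$ is the first element of $S$ after $i$.
\end{itemize}
A Schur complement and the Cauchy--Binet formula give
\[
1=\det(1-t\eta)=\det\Big(1-\sum_{k\in S}\mu_k(t)e_ke_k^t\Big)=\sum_{I\subset S}(-1)^{|I|}\,\Gamma_I\prod_{k\in I}\mu_k(t).
\]
Here $\mu_k(t)=m_kt+m_k't^2$ for some scalars $m'_k$, and $\Gamma_I>0$ is the Gram determinant of $(e_k)_{k\in I}$. If $I_0=\{k:\mu_k\ne0\}$ were non-empty, its term would have positive degree, greater than that of every other term. So every $m_k$ is zero.
\end{proof}

\subsection{Degree zero}
We quote four results on $D$-modules.
\begin{itemize}
\item[(D1)] \cite[\S5]{Li} Let $X$ be an affine spherical homogeneous space of a connected reductive group $R$, and let $S\subset R$ be a spherical subgroup. Suppose that a finitely generated $D(X)$-module is locally $\CZ(\f r)$-finite and is $(S,\nu)$-monodromic, for a character $\nu$ of $\f s$ that vanishes on the unipotent radical. Then it is regular holonomic.
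\item[(D2)] \cite[Ch.~VI]{KK} Formal power series solutions of a regular holonomic system converge.
\item[(D3)] \cite[\S8]{Ka} Consider a regular holonomic system on the complexification of a compact real analytic manifold. Its hyperfunction solutions on an open subanalytic subset are tempered distributions. After compactifying, this applies to the solutions of an algebraic regular holonomic system on the real points of a smooth affine variety.
\item[(D4)] \cite[Theorem 11.3.3, Proposition 5.4.13]{KS} The microsupport of the holomorphic solution complex is the characteristic variety. If no non-zero characteristic covector is conormal to a given real submanifold, then the restriction of the complex to it has microsupport in the set of restrictions of characteristic covectors.
\end{itemize}

Let $Q=M_QA_QN_Q$ be a minimal parabolic subgroup of $G_W$, with the Langlands decomposition given by $\theta$.

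\begin{lem}\label{cont}
Let $M$ be a Harish-Chandra module of $G_V$ and $\Sigma$ a finite-dimensional representation of $Q$. Every $\Lie(Q)$-equivariant map $\ell:M\to\Sigma$ extends continuously to the Casselman--Wallach globalization of $M$.
\end{lem}
\begin{proof}
Consider the following system for a family of $\Sigma$-valued functions $f_v$ that is linear in $v\in M$:
\begin{equation}\label{system}
\tfrac{d}{dt}\big|_{0}f_v(g\exp tX)=f_{Xv}(g),\qquad
\tfrac{d}{dt}\big|_{0}f_v(\exp(tZ)g)=Zf_v(g),
\end{equation}
for $X\in\f{so}(V)$ and $Z\in\Lie(Q)$. It defines a finitely generated $D$-module $\CM$ on the complexification $\mathbf G_V$ of $G_V$. The map $\ell$ gives a formal solution at $1$: the left invariant derivative of $f_v$ along $u\in U(\f g_V)$ is $\ell(uv)$.

\emph{Convergence.} Filter $\Sigma$ by characters of a Borel subalgebra $\f b\subset\f q$ of $\f g_W$. Then $\CM$ has a finite filtration whose pieces are quotients of the modules $\CM_\nu$, defined in the same way from $\f b$ and a character $\nu$. Each $\CM_\nu$ is monodromic for $\mathbf B\times\mathbf K_V^0$. This subgroup of $\mathbf G_V\times\mathbf G_V$ is spherical, because $G/H$ is absolutely spherical. Also $\CM_\nu$ is a quotient of $\BC[\mathbf G_V]\otimes M$, so it is locally $\CZ(\f g_V)$-finite \cite{Ko1}. By (D1), $\CM$ is regular holonomic. By (D2), our solution converges near $1$.

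\emph{Continuation.} Let $\f s$ be the real space of self-adjoint $Y\in\f{so}(V)$ with $YW\subset Fe$. By the Mostow and Iwasawa decompositions, $(s,Y,k)\mapsto s\exp(Y)k$ is an analytic diffeomorphism $A_QN_Q\times\f s\times K_V\to G_V$. Put $\rho(s\exp(Y)k)=|Y|$. This is the distance from the symmetric space of $G_W$ inside that of $G_V$. We identify covectors with elements of the Lie algebra by left translation and the form $\operatorname{Re}\tr$. Then $d\rho$ at $\exp Y$ is a positive multiple of $Y$, for $Y\ne0$.

Suppose that the functions $f_v\circ\exp$ extend analytically to the ball $|Y|<c$ in $\f s$. This is true for small $c$. The formula
\[
f_v(s\exp(Y)k)=s\,f_{kv}(\exp Y)
\]
then defines a solution of \eqref{system} on $\{\rho<c\}$. Indeed, the equations hold near $1$, and they persist by analyticity and $K_V$-equivariance. We show that this solution extends across each point $g=\exp Y$ with $|Y|=c$.

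A characteristic covector of $\CM$ at $g$ is a nilpotent element $\zeta_1+i\zeta_2\in\f g_V$, where $\zeta_1,\zeta_2\in\f{so}(V)$ are self-adjoint and each $\Ad(g)\zeta_j$ is orthogonal to $\Lie(Q)$. If $\zeta_1=0$, it is also semisimple, hence zero. So (D4) applies to $G_V\subset\mathbf G_V$. We claim that $\tr(\zeta_1Y)=0$.

Let $\mathbf V$ be $V\otimes\BC$ if $F=\BR$, and $V$ if $F=\BC$. Give it the inner product $\langle g^{-1}\cdot,g^{-1}\cdot\rangle$, where $\langle\ ,\ \rangle$ is defined by $\theta$. The operator $\eta=g(\zeta_1+i\zeta_2)g^{-1}$ on $\mathbf V$ is nilpotent, and $\eta^*=g(\zeta_1-i\zeta_2)g^{-1}$. The compression of $\Ad(g)\zeta_j$ to $W$ along $e$ is orthogonal to $\Lie(Q)$, so it lies in $\Lie(N_Q)$. Hence Lemma \ref{matrix} applies to a complete flag that passes through the hyperplane spanned by $W$ and is strictly lowered by $\Lie(N_Q)$.

The last basis vector $v_n$ is normal to $W$, so it is proportional to $g^2e$. The image of $Y$ is spanned by $e$ and $Ye$, and $Y^2e$ is a positive multiple of $e$. So this image is also spanned by $e$ and $g^2e$, and it lies in the span of the $v_i$ with $i\in S$. The operator $Y$ commutes with $g$, so it is self-adjoint for the new inner product. Therefore $\tr(\eta Y)=0$ by Lemma \ref{matrix}. The real part of this equation is the claim.

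Thus $d\rho$ is not in the microsupport of the solution complex on $G_V$ at $g$, and solutions on $\{\rho<c\}$ extend across $g$. By compactness of the sphere $|Y|=c$, the functions $f_v\circ\exp$ extend to a larger ball. It follows that the solution extends to all of $G_V$.

\emph{Growth.} By (D3) each $f_v$ is a tempered distribution. It is right $K_V$-finite and $\CZ(\f g_V)$-finite, so $f_v=f_v*\alpha$ for some $\alpha\in C_c^\infty(G_V)$ \cite[Theorem 1]{HC}. Hence $f_v$ has uniform moderate growth. As $M$ is finitely generated, one exponent serves for all $v$. By the Casselman--Wallach theorem, $v\mapsto f_v$ extends continuously to the globalization. So does $\ell(v)=f_v(1)$.
\end{proof}

\begin{lem}\label{auto}
Every $(\f h,K_W)$-invariant functional on $\pi^{\alg}$ extends continuously to $\pi$.
\end{lem}
\begin{proof}
Every Harish-Chandra module of $G$ is a quotient of an exterior tensor product, and globalization is exact. So assume $\pi=\pi_V\boxtimes\pi_W$. The functional is then a $(\f g_W,K_W)$-map $\varphi:\pi_V^{\alg}\to(\pi_W^\vee)^{\alg}$. Embed $\pi_W^\vee$ in some $\ind_Q^{G_W}\Sigma$ \cite[\S4.2]{Wa}. By Lemma \ref{cont}, the map $\ell(v)=\varphi(v)(1)$ extends continuously to $\pi_V$. The extension is $Q$-equivariant by density. So $v\mapsto(g\mapsto\ell(gv))$ is a continuous $G_W$-map $\pi_V\to\ind_Q^{G_W}\Sigma$ that extends $\varphi$. Its image lies in the closed subspace $\pi_W^\vee$.
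\end{proof}

\subsection{Higher degrees}
Call a functor $\Phi$ \emph{effaceable} if every object $X$ admits a surjection $X'\to X$ such that $\Phi(X')\to\Phi(X)$ is zero. If $\Phi_1\to\Phi\to\Phi_2$ is exact and $\Phi_1,\Phi_2$ are effaceable, then so is $\Phi$.

\begin{lem}\label{effalg}
For $i>0$, the functor $\RH_i(\f h,K_W;-)$ on Harish-Chandra modules of $G$ is effaceable.
\end{lem}
\begin{proof}
Choose elements of $\CZ(\f g)$ whose symbols restrict to a homogeneous system of parameters of $\BC[\f p]^K$. Let $\CZ_0$ be the polynomial algebra they generate. For a finite-dimensional $K$-module $\tau$, the module $P=U(\f g)\otimes_{U(\f k)}\tau$ is free over $\CZ_0$ \cite{KR}. So the complex computing $\RH_*(\f h,K_W;P)$ consists of projective $\CZ_0$-modules. Its associated graded complex is a Koszul resolution of $(\BC[\f p\cap\f h^\perp]\otimes\tau)^{K_W}$. Thus it is a projective resolution of $P_0=\RH_0(\f h,K_W;P)$.

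We claim that $P_0$ is finitely generated over $\CZ_0$. It suffices to show that all $K_W$-invariants of positive degree vanish at the nilpotent elements of $\f p\cap\f h^\perp$. An element of this space is $(X,-X')$, where $X\in\f p_V$ and $X'$ is its compression to $W$. (For $F=\BC$ we identify $\f p_V$ with $\f{so}(V)$.) Put $w=Xe$. By the first fundamental theorem for orthogonal groups, the invariants are integral over the functions $\tr X'^k$ and $q(X'^kw,w)$. If $X$ and $X'$ are nilpotent, these vanish, because
\[
\det(1-tX)=\det(1-tX')\big(1+t^2q((1-tX')^{-1}w,w)\big).
\]

Any Harish-Chandra module is a quotient of $P/IP$, for some $\tau$ and some cofinite ideal $I\subset\CZ_0$. The modules $P/I^nP$ have finite length, and their homology is $\mathrm{Tor}_i^{\CZ_0}(P_0,\CZ_0/I^n)$. By the Artin--Rees lemma, for $i>0$ and $n$ large this maps to zero in $\mathrm{Tor}_i^{\CZ_0}(P_0,\CZ_0/I)$.
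\end{proof}

\begin{lem}\label{contract}
Let $Q$ be any minimal parabolic subgroup of $G$. Some element of $\Lie(H\cap Q)$ acts with positive eigenvalues on the conormal space, at the base point, of the $H$-orbit of that point in $G/Q$.
\end{lem}
\begin{proof}
The group $Q$ is the stabilizer of self-dual flags $(V_i)$ of $V$ and $(W_j)$ of $W$. Append $V$ to the second flag. Let $\widetilde{\f s}$ consist of the endomorphisms of $V$ that kill $e$ and preserve both flags. Let $\widetilde{\mathcal N}$ consist of the endomorphisms $X$ with $XV_i\subset V_{i-1}$ and $XW_j\subset W_{j-1}+Fe$. Both spaces are stable under the involution $\iota$ whose fixed space is $\f{so}(V)$. Their fixed spaces are $\Lie(H\cap Q)$ and the conormal space.

We put the two flags and $e$ in normal form, as in \cite{MWZ}. Choose a splitting $V=\bigoplus V_{ij}$ of both flags for which the set $S=\{(i,j):e_{ij}\neq0\}$ is smallest. Then $S$ is an antichain for the product order. Otherwise an automorphism preserving both flags would remove the lower of two comparable components. Let $\bar S$ be the set of indices that are at most some element of $S$. Choose a strictly decreasing real function $t_{ij}$ that is positive on $\bar S-S$, zero on $S$ and negative outside $\bar S$. Let $Z\in\widetilde{\f s}$ act on $V_{ij}$ by $t_{ij}$.

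For $X\in\widetilde{\mathcal N}$ put $\alpha_X=q(X\,\cdot,e)$. The map $X\mapsto\alpha_X$ commutes with $Z$. Elements of its kernel strictly lower both flags, so $Z$ has positive eigenvalues on the kernel. In general $X$ strictly lowers the first flag, and $X-e\otimes\alpha_X$ strictly lowers the second. So $e\otimes\alpha_X$ has no component $V_{ij}\to V_{i'j'}$ with $(i',j')\geqslant(i,j)$. Hence $\alpha_X$ vanishes on $V_{ij}$ for $(i,j)\in\bar S$, and $Z$ has positive eigenvalues on the image as well.

The element $Z$ is central in $\widetilde{\f s}$ modulo an ideal of nilpotent endomorphisms. It therefore acts by a positive scalar on each composition factor of the $\widetilde{\f s}$-module $\widetilde{\mathcal N}$. The same holds for $\iota Z$. So $Z+\iota Z$ is the required element.
\end{proof}

\begin{lem}\label{effsm}
The spaces $\RH_i(H,\pi)$ are finite-dimensional. For $i>0$, the functor $\RH_i(H,-)$ on Casselman--Wallach representations of $G$ is effaceable.
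\end{lem}
\begin{proof}
Every $\pi$ is a quotient of some $\ind_Q^G\Sigma$, with $Q$ minimal and $\Sigma$ finite-dimensional. It suffices to show that $\RH_i(H,\ind_Q^G\Sigma)$ is finite-dimensional, and effaceable as a functor of $\Sigma$ for $i>0$. Finiteness for general $\pi$ then follows by dimension shifting.

The finitely many $H$-orbits on $G/Q$ give a functorial filtration of $\ind_Q^G\Sigma$. Consider the piece $I(\Sigma)$ of one orbit. After conjugating $Q$, the stabilizer is $S=H\cap Q$. By (H1) and (H2), $I(\Sigma)$ has a complete filtration whose $k$-th piece has homology $\RH_*(S,\Sigma\otimes\Sigma_k)$, where $\Sigma_k=\Sym^k\mathcal N\otimes\delta$. These spaces are finite-dimensional.

For $k$ large, the element given by Lemma \ref{contract} acts invertibly on $\wedge^\bullet\f s\otimes\Sigma\otimes\Sigma_k$. Then the absolute $\f s$-homology vanishes, and hence so does the relative homology. Thus $I(\Sigma)$ has the same homology as its quotient by a sufficiently deep step of the filtration. This proves finiteness. It also reduces effaceability to that of $\Sigma\mapsto\RH_i(S,\Sigma\otimes\Sigma_k)$ for each fixed $k$.

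Choose a Langlands decomposition $Q=M_QA_QN_Q$ such that $M_QA_Q$ contains a Levi factor of the algebraic group $S$. Let $\mathcal R$ be the space of functions on $Q/M_Q=N_QA_Q$ spanned by products of a polynomial on $N_Q$ and an exponential polynomial on $A_Q$. It is a union of finite-dimensional $Q$-modules that contain the constants. Put $\Sigma'=(\Sigma\otimes\Sigma_k)^*$. Then
\[
\RH^i(\f s,S\cap M_Q;\mathcal R\otimes\Sigma')=\RH^i\big((\f s\cap\f a_Q)\ltimes(\f s\cap\f n_Q),\mathcal R\otimes\Sigma'\big)^{S\cap M_Q}=0\qquad(i>0).
\]
To see the vanishing, filter $\Sigma'$ by characters trivial on $\f s\cap\f n_Q$. For $\f s\cap\f n_Q$ use the polynomial Poincar\'e lemma. For $\f s\cap\f a_Q$ use the surjectivity of $d/dx-c$ on exponential polynomials. So the finite-dimensional space $\RH^i(\f s,S\cap M_Q;\Sigma')$ already dies after tensoring with a finite-dimensional $Q$-submodule $\mathcal R_0\subset\mathcal R$. Dually, the surjection $\Sigma\otimes\mathcal R_0^*\to\Sigma$ induces zero on $\RH_i(S,-\otimes\Sigma_k)$.
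\end{proof}

\begin{proof}[Proof of Proposition \ref{basic}]
In degree zero, the dual map is the restriction of continuous invariant functionals to $\pi^{\alg}$. It is bijective by density and Lemma \ref{auto}. By Lemmas \ref{effalg} and \ref{effsm}, both sides are universal homological $\delta$-functors. So the map is bijective in every degree.
\end{proof}

\section{Lowering the corank and the proof for the complex case}\label{s:complex}

Let $\sigma$ be a representation of $G_E$ and $\mu$ a character of $F^\times$. We write $R_\mu\sigma$ for the representation of $G_{E\perp\BH}$ induced from $\mu\boxtimes\sigma$ on the stabilizer of an isotropic line. A statement holds for \emph{generic} $\mu$ if it holds outside a countable set. The letter $\nu$ denotes a character that does not depend on $\mu$ or on the representations. It may change from one occurrence to the next.

\subsection{Exchange of roots}\label{s:roots}
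Let $r\geqslant1$, and let $z$ be a standard basis of $V_0$ or of $V_0\otimes\BC$. We work over the corresponding field. Put $W_1=W\perp\langle z_r,z_{-r}\rangle$. Then $z'=(z_{1-r},\dots,z_{r-1})$ is a standard basis of the orthogonal complement of $W_1$. We mark the objects attached to $(W_1,V)$ and $z'$ with a prime. Put
\[
h=z_r\wedge z_{-r},\quad x_j=z_j\wedge z_{-r},\quad y_j=z_r\wedge z_{-j},\quad \f v=z_r\wedge W,\quad \f w=z_r\wedge z_r^\perp .
\]
For $0\leqslant j\leqslant r-1$, let $\f n_j$ be the nilradical of the stabilizer of the flag with ordered basis
\[
z_{r-1},\dots,z_{j+1},\ z_r,\ z_j,\dots,z_1,
\]
and let $\f a_j=\{X\in\f n_j:q(z_{-r},Xz_j)=0\}$. Inspection of the simple roots gives the following.
\begin{itemize}
\item[(E1)] We have $\f a_0=\f v\ltimes\f n(z')$.
\item[(E2)] For $j\leqslant r-2$, the space $\f b_j=\f a_j\cap\f a_{j+1}$ is an ideal of $\f n_j$, and
\[
\f a_j=\f b_j\oplus\langle x_{j+1}\rangle,\qquad\f a_{j+1}=\f b_j\oplus\langle y_j\rangle.
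\]
The form $\lambda'$ vanishes on $x_{j+1}$, $y_j$ and $[\f n_j,\f b_j]$, and $\lambda'([x_{j+1},y_j])=1$.
\item[(E3)] With $y=y_{r-1}$, we have $\f n(z)=\f n_{r-1}=\f a_{r-1}\oplus\langle y\rangle$. The characters $\lambda,\lambda'$ of $\f n(z)$ agree on $\f a_{r-1}$, while $\lambda(y)=1$ and $\lambda'(y)=0$. Moreover $\lambda'(\f w)=0$, and $h$ acts trivially on $\f n(z)/\f w$.
\end{itemize}
The group $G_W$ and the element $h$ preserve all these algebras and the form $\lambda'$. The elements $x_j,y_j$ commute with $G_W$ and have $h$-weights $-1,1$.

\subsection{The smooth side}

\begin{lem}\label{smooth}
The following hold for all $\mu$ outside a countable set that does not depend on $\pi_W$.
\begin{enumerate}
\item If $r=0$, then $B_i(R_\mu\pi_W,\pi_V)\simeq B_i(\pi_V,\pi_W)$.
\item If $r\geqslant1$, then $B_i(\pi_V,R_\mu\pi_W)\simeq B_i(\pi_V,\pi_W)$.
\end{enumerate}
\end{lem}
\begin{proof}
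(1) The case $W=0$ is trivial, so let $W\ne0$. Write $W\perp\BH=V\perp Fe'$ with $q(e',e')=-1$. The isotropic lines not contained in $V$ form one open $G_V$-orbit, that of $F(e+e')$. Its stabilizer is $G_W$. By (H1) it contributes $B_i(\pi_V,\pi_W)$.

The other lines form at most two closed orbits. Their stabilizers are parabolic subgroups of $G_V$. On the fibres of the bundles in (H2), the unipotent radical acts trivially. The factor $F^\times$ acts by $\mu$ times characters from a fixed countable set. By (H1), and (H3) for $\pi_V$, these pieces have zero homology for generic $\mu$.

(2) Put $\pi=\pi_V\boxtimes\pi_W$, $A_j=\exp\f a_j$ and $N_j=\exp\f n_j$. Let $L=F^\times\times\Delta G_W$, where $F^\times\subset G_V$ has Lie algebra $Fh$. By (H1) and (E1),
\[
B_i(\pi_V,R_\mu\pi_W)\simeq\RH_i(LA_0,\pi\otimes\mu\nu\otimes\xi'^{-1}),\qquad \xi'=\psi\circ\lambda'\circ\log.
\]
Induce $\mu\otimes\xi'^{-1}$ to $LN_j$, once from $LA_j$ and once from $LA_{j+1}$. By (E2) we get the two Schr\"odinger models, on the Schwartz space $\mathcal S(F)$, of a Heisenberg quotient of $N_j$. In both, $G_W$ acts trivially and $F^\times$ acts by twisted dilations. The Fourier transform identifies them, up to multiplying $\mu$ by a fixed character. By (H1) we may therefore replace $A_0$ successively by $A_1,\dots,A_{r-1}$.

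Now induce from $LA_{r-1}$ to $LN$, and take the Fourier transform once more. We obtain $\mathcal S(F)$ with the following action. The group $F^\times$ acts by twisted dilations, $A_{r-1}$ acts by $\xi'^{-1}$, and $\exp(ty)$ multiplies by the function $x\mapsto\psi(-tx)$. The subspace $\mathcal S(F^\times)$ is $\ind_H^{LN}\xi^{-1}$, and it contributes $B_i(\pi_V,\pi_W)$. The quotient has a complete filtration by characters $\mu\nu_k\otimes\xi'^{-1}$, with $\nu_k$ independent of $\mu$. By (E3), and (H3) for $\f w$, these contribute nothing for generic $\mu$.
\end{proof}

\subsection{Change of polarization}
The next lemma is a variant of the transfer theorem of \cite[Ch.~XI]{KV}. We use it in two situations. In each, $G$ is a special orthogonal group, $L\subset G$ is $\theta$-stable, and $\f q_\pm$ are parabolic subalgebras of $\f g$ with Levi factor $\f l$.
\begin{itemize}
\item[(a)] Here $F=\BC$, $G=G_{W_1}$ and $L=\BC^\times\times G_W$. The nilradical of $\f q_+$ is $\f v\oplus\f v$, and that of $\f q_-$ is $\f v\oplus\theta\f v\theta$. Thus $\f q_-$ is the complexified parabolic that defines $R_\mu$.
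\item[(b)] Here $F=\BR$, $G=G_{E\perp\BP\perp\BH}$ for a positive definite plane $\BP$, and $L=G_E\times\SO(\BP)\times\BR^\times$. Let $z\in\BP\otimes\BC$ and $x\in\BH$ be non-zero isotropic vectors. Then $\f q_+$ stabilizes $\langle z\rangle\subset\langle z,x\rangle$, and $\f q_-$ stabilizes $\langle x\rangle\subset\langle z,x\rangle$.
\end{itemize}
In both cases $\f q_\pm=\f l\oplus\f m_\pm\oplus\f c$. Here $\f c$ is the nilradical of a parabolic with Levi factor $\f m=\f m_-\oplus\f l\oplus\f m_+$, and $\f m_\pm$ are abelian. In (a) we have $\f m_+=0\oplus\f v$ and $\f c=\f v\oplus0$. In (b) we have $\f m_+=\BC\,z\wedge\theta x$ and $z\wedge x\in\f c$. So in both cases
\begin{equation}\label{kc}
\f m_+\subset\f k+\f c.
\end{equation}

\begin{lem}\label{polar}
Let $Z$ be a Harish-Chandra module of $L$, and put $c=\dim\f m_+$. For a generic character $\mu$ of the factor $F^\times$ there are isomorphisms
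\[
\RH_{i+c}(\f q_+,K\cap L;\Pi\otimes Z\otimes\mu)\simeq\RH_i(\f q_-,K\cap L;\Pi\otimes Z\otimes\mu\otimes\wedge^c\f m_+),
\]
natural in the bounded complex $\Pi$ of $(\f g,K)$-modules.
\end{lem}
\begin{proof}
For an $\f m$-module $M$, let $D(M)$ be the cone of the natural map of Chevalley complexes
\[
C^\bullet(\f m_+,M)\to M\to C_\bullet(\f m_-,M).
\]
Put $Z'=Z\otimes\mu\otimes\wedge^c\f m_+$. By Poincar\'e duality for $\f m_+$, it suffices to show that $D(C_\bullet(\f c,\Pi))\otimes Z'$ has zero $(\f l,K\cap L)$-homology. Nilpotent elements of $\f k$ act locally nilpotently on $\Pi$. So by \eqref{kc}, $\f m_+$ acts locally nilpotently on $\RH_*(\f c,\Pi)$. By (H4) it is enough to prove that the homology of $D(M)$ is $Z'$-negligible whenever $\f m_+$ acts locally nilpotently on $M$.

Such an $M$ has a left resolution by direct sums of modules $U(\f m)/U(\f m)\f m_+^k$. Each of these is a finite extension of copies of $M_0=U(\f m)/U(\f m)\f m_+$. Since $D$ is exact and bounded, we may assume $M=M_0$.

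Grade the complex of $U(\f l)$-bimodules $D(M_0)$ by giving $\f m_\pm$ degree $\pm1$. In degree $0$ it is the cone of the identity of $U(\f l)$. In degree $-k<0$ the complex $C_\bullet(\f m_-,M_0)$ is acyclic. In that degree $C^\bullet(\f m_+,M_0)$ has the form $\Phi_k\otimes U(\f l)$, with $\Phi_k$ finite-dimensional.

Let $\omega\in\CZ(\f l)$ be the Harish-Chandra projection of the Casimir element of $\f m$. As a function of the infinitesimal character $\Lambda$, it equals $(\Lambda+\rho,\Lambda+\rho)$ plus a constant, where $\rho$ is the half sum of the roots of $\f m_+$. The Casimir element acts on $M_0$ by right multiplication by $\omega$. By (H3) it acts on $\f m_+$-cohomology by left multiplication by $\omega$. By \cite{Ko1}, the bimodule $\Phi_k\otimes U(\f l)$ is supported on the pairs of infinitesimal characters $(\Lambda,\Lambda-\gamma)$, where $\gamma$ is a weight of $\Phi_k$. Hence the cohomology in degree $-k$ is killed on the left by a power of
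\[
\prod_\gamma\big(\omega(\Lambda)-\omega(\Lambda-\gamma)\big)=\prod_\gamma\big(2(\Lambda+\rho,\gamma)-(\gamma,\gamma)\big)\in\CZ(\f l).
\]
We must evaluate this at $\Lambda=\Lambda_0-d\mu$, with $\Lambda_0$ in a fixed finite set. We have $(d\mu,\gamma)=-k(d\mu,\alpha)$ for any root $\alpha$ of $\f m_+$. The function $\mu\mapsto(d\mu,\alpha)$ has countable fibres. So for generic $\mu$ none of the factors vanishes, for any $k$.
\end{proof}

\subsection{Proof for the complex case}

\begin{lem}\label{algC}
Let $F=\BC$ and $r\geqslant1$. For generic $\mu$, we have $b_i(\pi_V,R_\mu\pi_W)\simeq b_i(\pi_V,\pi_W)$.
\end{lem}
\begin{proof}
Put $M=\pi_V^{\alg}\otimes\pi_W^{\alg}$. Write $X^{(1)},X^{(2)}$ for the two copies in $\f g_V$ of $X\in\f{so}(V)$. By weights we mean weights of the circle subgroup of $K_V$ with generator $h^{(1)}+h^{(2)}$.

Apply (H5) and Lemma \ref{polar}(a) to $\Pi=C_\bullet(\f u',\pi_V^{\alg}\otimes\chi'^{-1})$. Since $\dim\f a_0=d-1$, we find that $b_i(\pi_V,R_\mu\pi_W)$ is a weight space of
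\begin{equation}\label{Nj}
\RH_{i+d-1}\big((\BC h^{(2)}\oplus\f g_W)\ltimes(\f a_j\oplus\f a_j),K_W;\ M\otimes\chi'^{-1}\otimes\BC_s\big)
\end{equation}
for $j=0$. Here $h^{(2)}$ acts on $\BC_s$ by a number $s$ that differs from $d\mu(h^{(2)})$ by a constant.

We pass from $j$ to $j+1$, first omitting $h^{(2)}$. On the homology of $\f g_W\ltimes(\f a_j\oplus\f b_j)$, the operators $x_{j+1}^{(2)}$ and $y_j^{(2)}$ have commutator $1$, by (E2). The first acts as the nilpotent element $x_{j+1}^{(1)}+x_{j+1}^{(2)}$ of $\f k_V$, so it is locally nilpotent. By (H6) we may replace $\f a_j\oplus\f a_j$ by $\f a_j\oplus\f a_{j+1}$, lowering the degree by one. Likewise $y_j^{(1)}$ is locally nilpotent on the homology of $\f g_W\ltimes(\f b_j\oplus\f a_{j+1})$. So we may go on to $\f a_{j+1}\oplus\f a_{j+1}$, raising the degree by one. These isomorphisms shift $h^{(1)}$ and $h^{(2)}$ by constants. By the long exact sequence for $h^{(2)}$, we may therefore take $j=r-1$ in \eqref{Nj}, after shifting $s$ and the weight. Put $\f a=\f a_{r-1}$ and $\f n=\f n(z)$.

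The operator $y^{(1)}$ on \eqref{Nj} raises weights by one. Its cone computes the same homology with $\f n\oplus\f a$ in place of $\f a\oplus\f a$. On that homology, $h^{(1)}$ has eigenvalues in a finite set independent of $s$, by (E3) and (H3). On the other hand, $h^{(2)}+s$ acts by zero, so these eigenvalues lie in $s+\mathbb Z$. Hence $y^{(1)}$ is bijective for generic $\mu$.

It follows that $y^{(1)}-1$ is injective, and that every weight space maps isomorphically onto its cokernel. This cokernel is
\begin{equation}\label{half}
\RH_{i+d-1}\big((\BC h^{(2)}\oplus\f g_W)\ltimes(\f n\oplus\f a),K_W;\ M\otimes\chi^{-1}\otimes\BC_s\big).
\end{equation}

Finally consider $\RH_*(\f g_W\ltimes(\f n\oplus\f a),K_W;M\otimes\chi^{-1})$. On it, $\kappa=y^{(2)}+1$ acts as $y^{(1)}+y^{(2)}\in\f k_V$, so it is locally nilpotent. Thus $y^{(2)}$ is invertible, and $\varpi=(h^{(2)}+s)(y^{(2)})^{-1}$ satisfies $[\varpi,\kappa]=1$. By (H6), the space \eqref{half} is $\coker\varpi\simeq\ker\kappa$, taken in degree $i+d-1$. Since $\kappa$ is surjective and $\chi(y^{(2)})=-1$, this kernel is $b_i(\pi_V,\pi_W)$.
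\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $F=\BC$]
The case $r=0$ is Proposition \ref{basic}. For $r\geqslant1$ and generic $\mu$, Lemma \ref{smooth}(2), induction on $r$ and Lemma \ref{algC} give
\[
B_i(\pi_V,\pi_W)\simeq B_i(\pi_V,R_\mu\pi_W)\simeq b_i(\pi_V,R_\mu\pi_W)\simeq b_i(\pi_V,\pi_W).\qedhere
\]
\end{proof}

\section{Proof for the real case}\label{s:real}

Let $F=\BR$. Let $\BP$ be a positive definite plane, $T=\SO(\BP)$, and $z\in\BP\otimes\BC$ a non-zero isotropic vector. We number the characters $\BC_n$ of $T$ so that $z$ has weight $1$. For a quadratic space $E$, the stabilizer of $\BC z$ in $\f g_{E\perp\BP}$ is
\[
\f q=\f t\oplus\f g_E\oplus\f v,\qquad \f v=z\wedge(E\otimes\BC).
\]
Put $a=\dim(\f v\cap\f k)=\dim E^+$. For a Harish-Chandra module $\sigma$ of $G_E$, consider the $(\f q,T\times K_E)$-module
\[
Z_n(\sigma)=\BC_{-n}\otimes\sigma\otimes\sgn .
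\]
For $n$ large it lies in the good range. So $\CL_j(Z_n(\sigma))=0$ for $j\neq a$, and
\[
C_n\sigma:=\CL_a(Z_n(\sigma))
\]
has finite length \cite[Theorems 5.35 and 5.99]{KV}. (If $T\times G_E$ misses a component of $G_{E\perp\BP}$, apply these theorems to the identity component and then induce.)

The proof rests on three lemmas.

\begin{lem}[Lowering the corank]\label{algR}
Let $r\geqslant1$. Take $\BP\otimes\BC=\langle z_r,z_{-r}\rangle$ and $z=z_r$. For $n$ large, $b_i(\pi_V,C_n\pi_W)\simeq b_i(\pi_V,\pi_W)$.
\end{lem}

\begin{lem}[Passing to a larger space]\label{up}
Let $V=W\perp\BR e$ and $W\perp\BP=V\perp\BR e'$, where $e,e'$ is an orthonormal basis of $\BP$. For $n$ large, $b_i(C_n\pi_W,\pi_V)\simeq b_i(\pi_V,\pi_W)$.
\end{lem}

\begin{lem}[Commuting the inductions]\label{commute}
Fix $\sigma$. For generic $\mu$, and for $n$ large depending on $\mu$, we have $C_nR_\mu\sigma\simeq R_{\mu\nu}C_{n-1}\sigma$. The character $\nu$ does not depend on $n$.
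\end{lem}

\begin{proof}[Proof of Theorem \ref{main} for $F=\BR$, and of Theorem \ref{discrete}]
We use induction on $r$, starting from Proposition \ref{basic}. Let $r\geqslant1$. Choose $\mu_1,\dots,\mu_r$ successively, each generic. Put $\sigma=R_{\mu_r}\cdots R_{\mu_1}\pi_W$, and then take $n$ large. With $\tau=C_{n-r}\pi_W$, repeated use of Lemma \ref{commute} gives
\[
C_n\sigma\simeq R_{\mu'_r}\cdots R_{\mu'_1}\tau,
\]
where $\mu_j'$ is a fixed translate of $\mu_j$. We may assume that all $\mu_j$ and $\mu_j'$ avoid the exceptional sets of Lemma \ref{smooth} for $\pi_V$.

The space $V$ is the sum of $W\perp\BH^r$ and a positive line. It is also the sum of $W\perp\BP\perp\BH^{r-1}$ and a negative line. As explained in Section \ref{s:triples}, the choice of these isometries does not affect $B_i$. Therefore
\begin{align*}
B_i(\pi_V,\pi_W)&\simeq B_i(\pi_V,\sigma)&&\text{by Lemma \ref{smooth}(2)}\\
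&\simeq B_i(C_n\sigma,\pi_V)&&\text{by Proposition \ref{basic} and Lemma \ref{up}}\\
&\simeq B_i(\pi_V,R_{\mu'_{r-1}}\cdots R_{\mu'_1}\tau)&&\text{by Lemma \ref{smooth}(1)}\\
&\simeq B_i(\pi_V,\tau)&&\text{by Lemma \ref{smooth}(2).}
\end{align*}
This proves Theorem \ref{discrete}. The pair $(W\perp\BP,V)$ has corank $r-1$. By induction, $B_i(\pi_V,\tau)$ is finite-dimensional and isomorphic to $b_i(\pi_V,\tau)$. By Lemma \ref{algR}, the latter is isomorphic to $b_i(\pi_V,\pi_W)$.
\end{proof}

\subsection{Lowering the corank}

\begin{proof}[Proof of Lemma \ref{algR}]
We apply Section \ref{s:roots} to the basis of Section \ref{s:theta}. The normalization for $(W_1,V)$ replaces $(q,\theta,z_i)$ by $(-q,-\theta,\sqrt{-1}\,z_i)$. This changes none of $\f n(z')$, $\lambda'$ and $\sgn$. So $\f u'=\f n(z')$ and $\chi'=\lambda'$. Put
\[
\mathsf H_i(\f a_j)=\RH_{i+\dim(\f a_j\cap\f k_V)}\big(\f g_W\ltimes\f a_j,K_W;\ \pi_V^{\alg}\otimes\pi_W^{\alg}\otimes\chi'^{-1}\otimes\sgn^r\big).
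\]
This space is graded by the weights of $T$. By (H5) and (E1), its part of weight $n$ for $j=0$ is $b_i(\pi_V,C_n\pi_W)$.

By (E2), $x_{j+1}$ and $y_j$ act with commutator $1$ on the homology of $\f g_W\ltimes\f b_j$. Their $\theta$-eigenvalues are $(-1)^{r+j+1}$ and $(-1)^{r+j}$. So exactly one of them lies in $\f k_V$, and that one acts locally nilpotently. By (H6), $\mathsf H_i(\f a_j)\simeq\mathsf H_i(\f a_{j+1})$, with a constant shift of weights. The change of homological degree in (H6) equals the change of $\dim(\f a_j\cap\f k_V)$.

It remains to adjoin $y=y_{r-1}$. It lies in $\f p_V$, so $\dim(\f a_{r-1}\cap\f k_V)=d$. It raises weights on $\mathsf H_i(\f a_{r-1})$ by one. The cone of $y$ computes the homology of $\f g_W\ltimes\f u$ twisted by $\chi'$. This has only finitely many weights, by (E3) and (H3). Hence $y$ is bijective between all sufficiently high weight spaces.

The cone of $y-1$ computes $b_*(\pi_V,\pi_W)$. On a graded space, $y-1$ is injective, and its cokernel is the direct limit of the weight spaces along $y$. Thus $b_i(\pi_V,\pi_W)$ is isomorphic to every sufficiently high weight space of $\mathsf H_i(\f a_{r-1})$.
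\end{proof}

\subsection{Passing to a larger space}
We analyse $C_n\pi_W|_{G_V}$ by means of an open orbit and its boundary. Restrictions of cohomologically induced modules are studied through orbits in a similar way in \cite{Os}.

\begin{proof}[Proof of Lemma \ref{up}]
Put $G=G_{W\perp\BP}$ and $Z_n=Z_n(\pi_W^{\alg})$. Boldface letters denote complexified groups, and $\mathbf U=\exp\f v$. The Hecke algebra $\CH$ of $G$ is an algebraic $D$-module on $\mathbf G$. It is generated by the Haar measure of $K$, subject to the relations that this generator is killed by $\f k$ and by the ideal of $\mathbf K$. We let $(\f q,T\times K_W)$ act by left translations and $(\f g_V,K_V)$ by right translations. For a module $\CM$ with these two actions put
\[
\Phi_j(\CM)=\RH_j(\f q,T\times K_W;\CM\otimes Z_n).
\]
Then $\Phi_a(\CH)$ is the restriction of $C_n\pi_W$ to $(\f g_V,K_V)$.

The function $t(g)=q(z,ge')$ on $\mathbf G$ is left invariant under $\mathbf G_W\mathbf U$ and right invariant under $\mathbf G_V$. It has $T$-weight $1$. It does not vanish identically on any component of $\mathbf K$. So we have an exact sequence
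\begin{equation}\label{loc}
0\to\CH\to\CH[t^{-1}]\to\CH[t^{-1}]/\CH\to0.
\end{equation}

\emph{The open orbit.} The group $\mathbf U\mathbf T$ acts simply transitively on the unit vectors that are not orthogonal to $z$. So multiplication identifies $\mathbf U\times\mathbf T\times\mathbf G_V$ with $\{t\neq0\}$. The three factors are $\theta$-stable, so $\mathbf K$ meets this set in $(\mathbf U\cap\mathbf K)\times\mathbf T\times\mathbf K_V$. Comparing generators and relations, we get
\[
\CH[t^{-1}]\simeq\mathcal D\otimes\BC[\mathbf T]\otimes\CH_V,\qquad \mathcal D=\BC[\f v\cap\f k]\otimes\Sym(\f v\cap\f p).
\]
Here $\CH_V$ is the Hecke algebra of $G_V$, and $\mathcal D$ is the $D$-module of distributions on $\f v$ along $\f v\cap\f k$. The pair $(\f g_W,K_W)$ acts by conjugation on the first factor and by left translation on the last. The group $K_W$ fixes the generator of $\mathcal D$, because it fixes the two Haar measures.

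The $\f v$-homology of $\mathcal D$ is a line, placed in degree $a$. On this line $K_W$ acts by $\wedge^a(\f v\cap\f k)=\sgn$. The algebra $\f g_W$ acts trivially, since its action extends to $\f{sl}(\f v)$. Hence $\Phi_j(\CH[t^{-1}])$ vanishes for $j\ne a$, and for $j=a$ it equals
\[
I=\RH_0(\f g_W,K_W;\CH_V\otimes\pi_W^{\alg}).
\]
By (H5), $\RH_i(\f g_V,K_V;\pi_V^{\alg}\otimes I)\simeq b_i(\pi_V,\pi_W)$.

\emph{The boundary.} The quotient $\CH/t\CH$ is a $D$-module on the smooth affine hypersurface $\mathbf X=\{t=0\}$. Let $h\in\f t$ satisfy $hz=z$. We claim that there is a monic polynomial $p$ with coefficients in $\CZ(\f g_V)$ such that $p(h)$ kills $\RH_*(\f v,\CH/t\CH)$.

For $g\in\mathbf X$, the vector $z_g=g^{-1}z$ is isotropic and lies in $V\otimes\BC$. Let $\f v_g$ be the nilradical of the stabilizer of $\BC z_g$ in $\f g_V$. Put $h_g=z_g\wedge v$, where $v\in V\otimes\BC$ is isotropic and $q(z_g,v)=1$. Then
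\[
\Ad(g)\f v_g\subset\f v,\qquad \Ad(g)h_g\in h+\f v.
\]
By finiteness of the Harish-Chandra homomorphism, there is a monic polynomial $p_0$ over $\CZ(\f g_V)$ with $p_0(h_g)\in\f v_gU(\f g_V)$. We take its coefficients invariant under the full orthogonal group, so that one $p_0$ serves for all $g$.

Let $\varphi$ be a left $\mathbf U$-invariant function on an open subset of $\mathbf X$. At $g$, its right derivatives along $\f v_g$ vanish, and its right derivative along $h_g$ equals the left action of $-h$. The same holds for all left $h$-derivatives and all right derivatives of $\varphi$. Since left and right actions commute, $p_0(-h)\varphi$ vanishes at $g$. So $p_0(-h)$ induces the zero differential operator on $\mathbf U\backslash\mathbf X$.

The sheaves of $\f v$-cohomology of $\CH/t\CH$ are the relative de Rham cohomology sheaves of $\mathbf X\to\mathbf U\backslash\mathbf X$. They are $D$-modules on the base, so $p_0(-h)$ kills them. By the Leray spectral sequence, a power of $p_0(-h)$ kills the global $\f v$-cohomology. Passing to homology shifts $h$ by a constant. This proves the claim.

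The last term of \eqref{loc} has an exhaustive increasing filtration with pieces $t^{-k}\CH/t^{1-k}\CH$, for $k\geqslant1$. The $k$-th piece is $\CH/t\CH$ with weights lowered by $k$. So $\Phi_*$ of this piece is killed by a power of $p(n+k)\in\CZ(\f g_V)$. Since $p$ is monic, for $n$ large every $p(n+k)$ acts invertibly on the contragredient of $\pi_V^{\alg}$. Thus $\Phi_*(\CH[t^{-1}]/\CH)$ is $\pi_V^{\alg}$-negligible. By \eqref{loc}, so are the kernel and cokernel of $C_n\pi_W\to I$. The lemma follows from (H4).
\end{proof}

\subsection{Commuting the inductions}

\begin{proof}[Proof of Lemma \ref{commute}]
We are in situation (b) of Lemma \ref{polar}. We choose $\mu$ so that this lemma applies for all integers $n$ at once, which excludes only a countable set. Let $a=\dim E^+$. The positive part of $E\perp\BH$ has dimension $a+1$, and the line $\f m_+$ has $T$-weight $1$. For every $(\f g,K)$-module $\Pi$ we obtain
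\begin{align*}
\RH_0(\f g,K;\Pi\otimes C_nR_\mu\sigma)&\simeq\RH_{a+1}(\f q_+,K\cap L;\Pi\otimes Z_n(\sigma)\otimes\mu\nu)\\
&\simeq\RH_a(\f q_-,K\cap L;\Pi\otimes Z_{n-1}(\sigma)\otimes\mu\nu)\\
&\simeq\RH_0(\f g,K;\Pi\otimes R_{\mu\nu}C_{n-1}\sigma).
\end{align*}
The first and last steps each use (H5) twice, and the middle step is Lemma \ref{polar}. All three are natural in $\Pi$. For a Harish-Chandra module $X$, the dual of $\RH_0(\f g,K;\Pi\otimes X)$ is $\Hom_{\f g,K}(\Pi,X^\vee)$. Yoneda's lemma now gives the isomorphism.
\end{proof}

\begin{thebibliography}{AGKL}
\bibitem[AGKL]{AGKL} A.~Aizenbud, D.~Gourevitch, B.~Kr\"otz, G.~Liu, \emph{Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture}, Math. Z. 283 (2016).
\bibitem[BK]{BK} J.~Bernstein, B.~Kr\"otz, \emph{Smooth Fr\'echet globalizations of Harish-Chandra modules}, Israel J. Math. 199 (2014).
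\bibitem[BD]{BD} J.-L.~Brylinski, P.~Delorme, \emph{Vecteurs distributions $H$-invariants pour les s\'eries principales g\'en\'eralis\'ees d'espaces sym\'etriques r\'eductifs et prolongement m\'eromorphe d'int\'egrales d'Eisenstein}, Invent. Math. 109 (1992).
\bibitem[Ch]{Ch} C.~Chen, \emph{The local Gross--Prasad conjecture over Archimedean local fields}, arXiv, 2021.
\bibitem[CL]{CL} C.~Chen, Z.~Luo, \emph{The local Gross--Prasad conjecture over $\BR$: epsilon dichotomy}, arXiv, 2022.
\bibitem[CS]{CS} Y.~Chen, B.~Sun, \emph{Schwartz homologies of representations of almost linear Nash groups}, J. Funct. Anal. 280 (2021).
\bibitem[F\O]{FO} J.~Frahm, B.~\O rsted, \emph{The compact picture of symmetry breaking operators for rank one orthogonal and unitary groups}, arXiv:1404.1171.
\bibitem[GG]{GG} W.~L.~Gan, V.~Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).
\bibitem[GGP]{GGP} W.~T.~Gan, B.~Gross, D.~Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
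\bibitem[Gi]{Gi} V.~Ginzburg, \emph{Harish-Chandra bimodules for quantized Slodowy slices}, Represent. Theory 13 (2009).
\bibitem[GGS]{GGS} R.~Gomez, D.~Gourevitch, S.~Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).
\bibitem[GP1]{GP1} B.~Gross, D.~Prasad, \emph{On the decomposition of a representation of $\SO_n$ when restricted to $\SO_{n-1}$}, Canad. J. Math. 44 (1992).
\bibitem[GP2]{GP2} B.~Gross, D.~Prasad, \emph{On irreducible representations of $\SO_{2n+1}\times\SO_{2m}$}, Canad. J. Math. 46 (1994).
\bibitem[HC]{HC} Harish-Chandra, \emph{Discrete series for semisimple Lie groups II}, Acta Math. 116 (1966).
\bibitem[HT]{HT} H.~Hecht, J.~Taylor, \emph{A remark on Casselman's comparison theorem}, Progr. Math. 158, Birkh\"auser, 1998.
\bibitem[JSZ]{JSZ} D.~Jiang, B.~Sun, C.-B.~Zhu, \emph{Uniqueness of Bessel models: the Archimedean case}, Geom. Funct. Anal. 20 (2010).
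\bibitem[Ka]{Ka} M.~Kashiwara, \emph{The Riemann--Hilbert problem for holonomic systems}, Publ. RIMS 20 (1984).
\bibitem[KK]{KK} M.~Kashiwara, T.~Kawai, \emph{On holonomic systems of microdifferential equations III}, Publ. RIMS 17 (1981).
\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[KV]{KV} A.~Knapp, D.~Vogan, \emph{Cohomological induction and unitary representations}, Princeton Univ. Press, 1995.
\bibitem[Kob]{Kob} T.~Kobayashi, \emph{Shintani functions, real spherical manifolds, and symmetry breaking operators}, Dev. Math. 37, Springer, 2014.
\bibitem[Ko1]{Ko1} B.~Kostant, \emph{On the tensor product of a finite and an infinite dimensional representation}, J. Funct. Anal. 20 (1975).
\bibitem[Ko2]{Ko2} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).
\bibitem[KR]{KR} B.~Kostant, S.~Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. 93 (1971).
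\bibitem[Li]{Li} W.-W.~Li, \emph{On the regularity of $D$-modules generated by relative characters}, Transform. Groups 27 (2022); arXiv:1905.08135.
\bibitem[Lo]{Lo} I.~Losev, \emph{Dimensions of irreducible modules over W-algebras and Goldie ranks}, Invent. Math. 200 (2015).
\bibitem[Luo]{Luo} Z.~Luo, \emph{A local trace formula for the local Gan--Gross--Prasad conjecture for special orthogonal groups}, arXiv, 2020.
\bibitem[MWZ]{MWZ} P.~Magyar, J.~Weyman, A.~Zelevinsky, \emph{Multiple flag varieties of finite type}, Adv. Math. 141 (1999).
\bibitem[Ma]{Ma} H.~Matumoto, \emph{$C^{-\infty}$-Whittaker vectors corresponding to a principal nilpotent orbit of a real reductive linear Lie group, and wave front sets}, Compos. Math. 82 (1992).
\bibitem[MW]{MW} C.~M\oe glin, J.-L.~Waldspurger, \emph{La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012).
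\bibitem[Mu]{Pre} \emph{Multiplicity one for Harish-Chandra modules and automatic continuity}, preprint, arXiv:2612.49099.
\bibitem[Os]{Os} Y.~Oshima, \emph{On the restriction of Zuckerman's derived functor modules $A_{\f q}(\lambda)$ to reductive subgroups}, Amer. J. Math. 137 (2015).
\bibitem[Wa]{Wa} N.~Wallach, \emph{Real reductive groups I, II}, Academic Press, 1988 and 1992.
\bibitem[XY]{XY} J.~Xiao, J.~Yu, \emph{A proof of Casselman's comparison conjecture}, arXiv:2611.25367.
\bibitem[Xue]{Xue} H.~Xue, \emph{Bessel models for unitary groups and Schwartz homology}, preprint, 2020.
\bibitem[Ya]{Ya} H.~Yamashita, \emph{Cayley transform and generalized Whittaker models for irreducible highest weight modules}, Ast\'erisque 273 (2001).
\end{thebibliography}

\end{document}
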